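# Hilbert's sixteenth problem for plane curves, up to a constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arrangement $T$ of disjoint ovals in $\mathbb{RP}^2$, let $N_m(T)$ be the largest number of disjoint nests of depth $m$ in $T$. We prove that the least degree of a nonsingular real algebraic curve whose ovals form $T$ equals $\max_m m\sqrt{N_m(T)}$, up to absolute constant factors. The lower bound is a new restriction: a curve of degree $d$ has at most $49d^2/m^2$ disjoint nests of depth $m$. The upper bound is a construction that realizes every arrangement exactly, with no additional ovals.

## 1. Introduction

The first part of Hilbert's sixteenth problem asks which arrangements of ovals occur on nonsingular real plane curves of degree $d$. The answer is known only for $d\le 7$; see [16, 5]. In degree $9$, even maximal curves with three nests are the subject of a conjecture of Korchagin, proved in part by Fiedler-Le Touzé [4]. Here we answer Hilbert's question for all arrangements, up to a constant factor in the degree.

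An *arrangement* $T$ is a finite nonempty collection of disjoint ovals in $\mathbb{RP}^2$, up to isotopy. It is *realizable in degree $d$* if it is the collection of all ovals of a nonsingular real curve of degree $d$. For odd $d$, the curve also has a one-sided component.

A *nest of depth $m$* is a set of $m$ ovals, each surrounding the next. Two nests are *disjoint* if their outermost ovals bound disjoint discs. Let $N_m(T)$ be the largest number of pairwise disjoint nests of depth $m$ in $T$, and put
$$w(T)=\max_{m\ge1}\ m\sqrt{N_m(T)}.$$

**Theorem 1.** *Let $T$ be any arrangement.*

*(a) If $T$ is realizable in degree $d$, then $d\ge w(T)/7$.*

*(b) $T$ is realizable in every degree $d\ge 10^7\,w(T)$.*

Part (a) follows from the next inequality.

**Theorem 2.** *If a nonsingular real plane curve of degree $d$ has $N$ disjoint nests of depth $m$, then $\lfloor m/6\rfloor\sqrt N\le d$.*

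Write $d(T)$ for the least degree in which $T$ is realizable. The constants implied by $O$ and $\asymp$ below are absolute.

**Corollary 3.**

1. *An arrangement consisting of $N$ disjoint nests of depth $m$ has $d(T)\asymp m\sqrt N$.*
2. *If $T'$ is obtained from $T$ by erasing any ovals, empty or not, then $d(T')=O(d(T))$.*
3. *Taking $k$ copies of $T$ side by side gives least degree $\asymp\sqrt k\,d(T)$. Replacing each oval by $k$ parallel ovals gives least degree $\asymp k\,d(T)$.*
4. *An arrangement with $n$ ovals and maximal nest depth $h$ has $d(T)=O(\sqrt{nh})$.*

Each statement follows from the corresponding property of $w$. For the last one, use $mN_m\le n$.

### Previous results

For $n$ ovals and maximal depth $h$, the theorems of Harnack [7] and Bézout give $d(T)\ge\max(\sqrt{2n},2h)$. A union of circles gives $d(T)\le 2n$, and Santos [11] extended this bound to nodal curves. Viro's patchworking [13] does much better for many families of arrangements. Orevkov and Kharlamov [10] proved that $\exp(\Theta(d^2))$ arrangements occur in degree $d$. Their best upper bound for the constant in the exponent [8] comes from Arnold's inequalities [1].

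These restrictions do not detect $w$. It is shown in [10] that, for some absolute $\alpha>0$, every arrangement of depth less than $\lfloor\alpha d\rfloor$ that obeys Harnack's bound also obeys the Bézout restrictions formulated there, for auxiliary curves of all degrees.

For example, fix $0<\varepsilon<\alpha$ and take $\lceil 50/\varepsilon^2\rceil$ disjoint nests of depth $\lfloor\varepsilon d\rfloor$. This arrangement has only $O_\varepsilon(d)$ ovals. For large $d$ it satisfies those Bézout restrictions and the inequalities of Harnack, Petrovsky and Arnold. Theorem 1(a) prohibits it.

To my knowledge, both parts of Theorem 1 are new. Because of the constants, they give no new information in small degrees. In particular, they do not settle the remaining case of Korchagin's conjecture.

### Methods and tools

The proof of Theorem 2 applies the Borsuk–Ulam theorem to a space of polynomials, as in the work of Stone–Tukey [12] and Guth–Katz [6]. We then apply Arnold's inequalities to the resulting auxiliary curve.

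The construction repeatedly doubles a curve. Doubling goes back to Wiman [15], and Orevkov [9] iterated it to obtain many nonempty ovals. We double nodal curves. The nodes control how the parallel copies merge and where new ovals appear.

Besides Bézout's theorem, we use four classical facts.

**(H)** A nonsingular real curve of degree $d$ has at most $(d-1)(d-2)/2+1$ real components, and hence at most $d^2/2$ ovals [7].

**(A)** A nonsingular real curve of degree $2k$ has at most $(k-1)(k-2)+2$ nonempty ovals, that is, ovals surrounding another oval. This is a weak form of Arnold's inequalities [1, 16].

**(B)** Let a real plane curve, possibly reducible, have only nodes as singularities. Choose a conjugation-invariant set of nodes, and one of the two smoothings at each chosen real node. Then an arbitrarily small real perturbation of the same degree smooths the chosen nodes as prescribed and retains the others (Brusotti [3]).

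**(I)** The nodes of an irreducible nodal plane curve of degree $e$ impose independent conditions on forms of any degree $\ge e-3$ [2, Appendix A].

## 2. The restriction

**Proof of Theorem 2.** Let $C$ be the curve and put $s=\lfloor m/6\rfloor$. If $s\le1$, the claim follows from (H). Assume $s\ge2$ and $N\ge1$. Then (H) gives $N\le d^2/24$.

Let $k$ be the least positive integer with $2k^2+3k\ge6N$. Then $k\ge2$, and minimality gives $2k^2-k\le6N$. Hence
$$k\le2\sqrt N,\qquad 2k<d,\qquad (k-1)(k-2)+2\le k^2-\tfrac k2\le3N. \tag{1}$$

From each nest take $6s$ ovals, and divide them into six *blocks* of $s$ consecutive ovals. There are $6N$ blocks in all.

Regard a real form $P$ of degree $2k$ as a function on $\mathbb{RP}^2$ by evaluating it on unit vectors. For an oval $O$ of $C$, put
$$\sigma_O(P)=\max\bigl(\min_O P,\,0\bigr)+\min\bigl(\max_O P,\,0\bigr).$$
This is a continuous odd function of $P$. It vanishes if $P$ has a zero on $O$. Otherwise it has the sign of $P$ on $O$.

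The space of forms of degree $2k$ has dimension $2k^2+3k+1>6N$. By the Borsuk–Ulam theorem, there is a form $P\ne0$ such that
$$\sum_{O\in B}\sigma_O(P)=0\quad\text{for every block }B.$$
Call a block *crossed* if $P$ has a zero on each of its ovals. Every uncrossed block contains an oval on which $P>0$ and an oval on which $P<0$. Choose such a pair in each uncrossed block.

Let $P'$ be a nonsingular form so close to $P$ that these strict signs persist. In the annulus between a chosen pair, the zero set of $P'$ separates the two boundary circles. It therefore contains an oval surrounding the inner boundary circle. These annuli are pairwise disjoint.

The ovals of $P'$ obtained from one nest of $C$ are themselves nested, so all but at most one of them are nonempty. By (A) and (1), there are at most $N+3N$ uncrossed blocks. Thus at least $2N$ blocks are crossed.

It follows that $P$ has a zero on at least $2Ns$ ovals of $C$. Since $C$ is irreducible and $2k<d$, the curves $C$ and $P=0$ have no common component. The number of zeros of $P$ on an oval, counted with multiplicity, is even. Bézout's theorem now gives
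$$4Ns\le 2kd\le4\sqrt N\,d.\qquad\blacksquare$$

**Proof of Theorem 1(a).** If $m\ge35$, then $\lfloor m/6\rfloor\ge m/7$, so $m\sqrt{N_m}\le7d$. If $m<35$, then (H) gives $m^2N_m\le md^2/2<49d^2$. $\blacksquare$

The rest of the paper proves part (b). We view $T$ at a sequence of scales, where one oval at scale $b$ stands for up to $b$ nested ovals of $T$. At scale $b$ the picture has $O(w^2/b^2)$ ovals, and we realize it in degree $O(w/b)$. Each step divides the scale by $32$ and multiplies the degree by exactly $32$. The number of steps is unbounded, so it is essential that the finer detail costs no additional degree.

## 3. Diagrams and cables

A *diagram* consists of finitely many disjoint ovals in $\mathbb R^2$ and finitely many disjoint *chords*. A chord is an embedded arc that meets the ovals exactly at its two endpoints. Near a chord, the diagram looks like the letter H, with the chord as its crossbar. Contracting every chord to a point gives a curve with crossings.

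A diagram is *algebraic of degree $e$* if this contracted curve is isotopic to the real locus of a real projective curve of degree $e$ such that:

- the curve is irreducible over $\mathbb C$;
- it has no real points at infinity;
- all its singularities are real nodes with two real branches.

The following operations preserve this property and the degree.

- **Deletion** of a chord. This smooths a node, which is possible by (B).
- **Surgery** on a chord. Replace the H by the same figure turned through a right angle, so that it has two horizontal strands and a vertical chord. The contracted curve does not change.
- **Band sum** along a chord. This is surgery followed by deletion of the new chord.

Let $n\ge2$ be a power of two. Assign to each chord $c$ of a diagram a *merging number* $j(c)\in\{0,\dots,n-1\}$. An *$n$-cable* of the diagram is formed as follows.

1. Replace each oval by $n$ close parallel copies.
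2. At each chord $c$, number the copies of each of its two strands from $1$ to $n$, starting with the copy nearest to $c$.
3. For $i=1,\dots,j(c)$, join the two copies numbered $i$ by a band along $c$. Each band runs inside the preceding one.
4. Join the two copies numbered $j(c)+1$ by a chord running inside all these bands.
5. Optionally add *rungs*. These are short chords joining consecutive copies of an oval, placed at distinct positions along it and away from the old chords.

**Lemma 4.** *Let a diagram with $\kappa$ chords be algebraic of degree $e$. If $\kappa+2\rho\le e^2/2$, then every $n$-cable of it with $\rho$ rungs is algebraic of degree $ne$.*

**Proof.** First let $n=2$, and let $G=0$ realize the diagram. At the position of each rung, choose a short arc of the smooth real locus. Take these arcs disjoint.

We claim that some real polynomial $A$ of degree at most $e$ has any prescribed signs at the nodes and changes sign on each of these arcs. By (I), the nodes impose independent conditions. Add two points on each arc, one point at a time. Before each addition, the polynomials vanishing at all previous points form a space of dimension at least
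$$\tfrac12(e+1)(e+2)-\tfrac12e^2\ge2.$$
One of them is not a multiple of $G$. Since $G$ is irreducible, that polynomial does not vanish identically on the arc. So the new point can be chosen to impose an independent condition. We can therefore prescribe the values of $A$ at all $\kappa+2\rho$ points, which proves the claim.

The sign conditions are open. Regarding $A$ as a form of degree $e$, we may thus assume that $A=0$ meets $G=0$ transversally at $e^2$ smooth points. For small $\varepsilon>0$, the curve $G-\varepsilon A=0$ is nonsingular by Bertini's theorem. It meets $G=0$ transversally at the same $e^2$ points. Consider the nodal curve
$$G\,(G-\varepsilon A)=0.$$

Away from the nodes of $G$, its real locus consists of two close strands that cross at the zeros of $A$. Retain one such crossing on each chosen arc. Smooth all the other real crossings of these two strands so as to leave the strands parallel. Smooth all imaginary intersection points as well. This is possible by (B).

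Near a node of $G$, the real locus is a cross together with the two branches of a hyperbola. The hyperbola lies in the two opposite sectors where $G$ has the same sign as $A$, so we may choose either pair of sectors. Draw the original chord as the crossbar of an H.

- If the hyperbola lies in the left and right sectors, we get the contraction of the cable with $j(c)=0$.
- If it lies in the upper and lower sectors, we get the contraction of the cable with $j(c)=1$.

Thus the real locus is the required one. Both factors are irreducible, and at least one of their intersection points was smoothed because $\rho<e^2$. The normalization of the resulting curve is therefore connected, so the curve is irreducible.

For $n>2$, use induction. First take the $2$-cable with merging numbers $\lfloor 2j(c)/n\rfloor$, including the rungs that will lie between the two middle copies. Then take an $(n/2)$-cable of the result. In this second cable, give each old chord the number $j(c)\bmod(n/2)$, give each rung already present the number $0$, and add the remaining rungs. The numerical hypothesis holds at both stages. $\blacksquare$

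## 4. Operations on trees

A collection of ovals in $\mathbb R^2$ is determined up to isotopy by its rooted tree. The vertices are the complementary regions, the edges are the ovals, and the root is the unbounded region. We picture the root at the top and never count it as a leaf. We write $|U|$ for the number of edges of a tree $U$.

A *marked tree* is a rooted tree with a finite family of chords, each joining two distinct edges that have a common vertex. A diagram in which every chord joins distinct ovals has a marked tree. A marked tree is *algebraic of degree $e$* if it comes from some diagram that is algebraic of degree $e$. The arguments below apply to every diagram with the given marked tree.

Suppose a chord joins distinct edges $X=vx$ and $Y=vy$. The band sum along it identifies $X$ with $Y$ and $x$ with $y$. The region $v$ stays connected, because it is cut along an arc joining two different boundary components. We call this operation a *fold*. We delete any further chords between $X$ and $Y$; all other chords persist. If $y$ is a leaf, the effect on the underlying tree is to erase $Y$.

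Call a marked tree *acyclic* if the graph whose vertices are its ovals and whose edges are its chords is a forest. An acyclic marked tree $U$ has fewer than $|U|$ chords.

**Lemma 5.** *The marked tree of an $n$-cable of an acyclic marked tree is obtained as follows. Subdivide every edge into $n$ copies. For each chord $c$, identify the first $j(c)$ copies of its two edges, counted from their common vertex, and join the next two copies by a chord. Then add the rungs.*

**Proof.** It suffices to show that every band joins distinct ovals when it is attached, so that it is a fold, and that the resulting chords also join distinct ovals.

Form a graph whose vertices are the copies and whose edges are the bands and the chords other than rungs. It maps to the forest of ovals and chords. This map is locally injective, because each copy meets at most one band or chord coming from a given old chord. Hence the graph has no cycles, and no path in it joins two different copies of one oval. This proves both assertions. $\blacksquare$

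An *$n$-refinement* of an acyclic marked tree $U$ is obtained from an $n$-cable without rungs by shortening some leaf edges. Precisely, from each leaf edge of $U$ we may remove up to $n-1$ copies, starting at the leaf, provided that no band or chord meets the removed copies.

A *flag* is a pair $(X,v)$, where $v$ is an endpoint of the edge $X$. Every edge has an upper flag and a lower flag.

Let $P$ be a rooted tree with at least one edge, in which the children of each vertex are linearly ordered. To attach $P$ at $(X,v)$ as a *bush*, identify its root with $v$ and add:

- a chord from $X$ to the first edge at the root of $P$;
- a chord between every two consecutive edges descending from the same vertex of $P$.

A *full bush* also has a chord from every edge of $P$ to each of its child edges. A bush of height one with $t$ edges is a *chain of length $t$*. A chain of length one is an *ear*. Several bushes may be attached at the same flag. Attaching chains preserves acyclicity.

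The next three lemmas make bushes from chains, chains from ears, and ears from bushes.

**Lemma 6.** *Let $U'$ be an $n$-refinement of an acyclic marked tree $U$. Let $W$ be obtained from $U'$ by attaching $r$ full bushes of height at most $n/2$, with $t_1,\dots,t_r$ leaves. Then there is a marked tree $V$, obtained from $U$ by attaching chains of lengths $t_1,\dots,t_r$, such that $W$ results from an $n$-cable of $V$ with $(n-1)|V|$ rungs by folds and deletions.*

**Proof.** Give the chords of $U$ the merging numbers that define $U'$. Put one rung between every two consecutive copies of every edge of the tree $V$ constructed below.

Consider a bush $P$ attached at a flag $(Z,z)$ of $U'$. The edge $Z$ comes from a copy of some edge $X$ of $U$. Number the copies $X_1,\dots,X_n$ and their endpoints $v_0,\dots,v_n$, starting at an end $v_0$ of $X$ chosen so that $z=v_j$ with $j\le n/2$. Then $Z$ is $X_j$ or $X_{j+1}$.

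Let the leaves of $P$, in order, have depths $h_1,\dots,h_t$. For $k\ge2$, let $a_k$ be the depth at which the paths to leaves $k-1$ and $k$ diverge. Put $a_1=0$.

Attach a chain $E^1,\dots,E^t$ at $(X,v_0)$, and write $E^0=X$. Give the chord between $E^{k-1}$ and $E^k$ the merging number $j+a_k$. This is at most $n-1$.

By Lemma 5, the first $j$ copies of each $E^k$ are identified with $X_1,\dots,X_j$. The remaining copies form the tree $P$ rooted at $v_j$, with its $k$-th leaf prolonged by a tail of $n-j-h_k\ge0$ edges.

The chords of the chain become the chords between consecutive sibling edges of $P$, together with a chord from $X_{j+1}$ to the first edge of $P$. The rungs supply all chords between parent and child edges of $P$. If $j\ge1$, they also supply a chord from $X_j$ to the first edge of $P$. So every required chord is present.

Do this for all the bushes. Starting at the leaves, fold along rungs to erase the tails and the copies omitted from $U'$. This is possible because all bushes are attached at vertices of $U'$. Finally, delete the superfluous chords. $\blacksquare$

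We next need a simple observation.

$(*)$ *Suppose an oval surrounds exactly one other oval, and the two are joined by $t\ge1$ chords. These chords cut the annulus between the ovals into $t$ discs. Surgery on all of them replaces the two ovals by the boundaries of these discs. The result is $t$ empty ovals joined cyclically by chords. Deleting one chord leaves them joined in a row, starting at whichever oval we choose.*

**Lemma 7.** *Let $U'$ be a $4$-refinement of an acyclic marked tree $U$. Let $W$ be obtained from $U'$ by attaching $r$ chains of total length $t$. Then there is a marked tree $V$, obtained from $U$ by attaching $r$ ears, such that $W$ results from a $4$-cable of $V$ with at most $3|V|+t$ rungs by surgeries and deletions.*

**Proof.** Apply Lemma 6 with each chain replaced by a full bush that is a path of two edges. Such a bush has one leaf, so it comes from one ear.

For a desired chain of length $t'$, put $t'$ rungs instead of one between the two copies that become this path, and retain them. Then apply $(*)$. Start the row at the oval that carries the attaching chord. $\blacksquare$

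**Lemma 8.** *Let $P$ be a bush, and prescribe a total of $a$ ears at flags of its edges. There is a full bush $P^+$ with $2|P|+a$ edges and height at most $\operatorname{height}(P)+2$ from which $P$ with these ears is obtained by folds and deletions.*

**Proof.** For each edge $Y$ of $P$, add the following at its lower endpoint, after its existing children:

- one leaf edge for each ear required at the lower flag of $Y$;
- one edge $Y^*$, which carries one leaf edge for each ear required at the upper flag of $Y$.

This defines $P^+$. Its parent–child chords make the edges of the first kind into ears at the lower flag of $Y$.

Now fold $Y^*$ with $Y$. This identifies the lower endpoint of $Y^*$ with the upper endpoint of $Y$. The children of $Y^*$ therefore become ears at the upper flag of $Y$. Do this for every $Y$, and delete the superfluous chords. $\blacksquare$

## 5. Coarse versions of an arrangement

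Place the arrangement $T$ in $\mathbb R^2$ and identify it with its rooted tree. Write $w=w(T)\ge1$.

### Branches

The *height* of an edge is the greatest length of a descending path that begins with it. At each vertex, order the descending edges by nonincreasing height. This orders the leaves from left to right. Let $x_1$ be the first leaf.

For a leaf $x$, let $\delta(x)$ be its depth. Let $\alpha(x)$ be the depth at which the paths from the root to $x$ and to the preceding leaf diverge, with $\alpha(x_1)=0$. Put
$$\ell(x)=\delta(x)-\alpha(x).$$

The last $\ell(x)$ edges on the path to $x$ are exactly the edges whose first descendant leaf is $x$. These sets partition the edges of $T$, and the edges belonging to $x$ have heights $\ell(x),\dots,1$.

Ovals of height exactly $m$ bound disjoint discs, and each is the outer oval of a nest of depth $m$. Conversely, the outer oval of any nest of depth $m$ equals or surrounds an oval of height exactly $m$. Hence
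$$\#\{x:\ell(x)\ge m\}=N_m(T)\le w^2/m^2. \tag{2}$$
In particular, the $k$-th largest value of $\ell$ is at most $w/\sqrt k$.

If $x$ is the first leaf below a vertex $v$, and $y$ is another leaf below $v$, then
$$\delta(y)\le\delta(x)\quad\text{and}\quad\ell(y)\le\ell(x). \tag{3}$$
The first inequality comes from the ordering. The second then follows from $\alpha(x)\le\operatorname{depth}(v)\le\alpha(y)$.

### Scales

Let $L\ge1$ be the least integer with $32^{L-1}\ge w$. Then $32^L\le1024\,w$. For $0\le i\le L$, put
$$b_i=32^{L-i},\qquad S_i=\{x_1\}\cup\{x:\ell(x)>b_i/32\}.$$
These sets increase from $S_0=\{x_1\}$ to the set $S_L$ of all leaves. The *generation* of a leaf $x$ is the least $i$ with $x\in S_i$.

For $x\ne x_1$, let $p(x)$ be the last leaf before $x$ whose generation is at most that of $x$. If $x\in S_i$, then $p(x)\in S_i$.

The paths to $x$ and $p(x)$ diverge at depth exactly $\alpha(x)$. To see this, let $v$ be the ancestor of $x$ at that depth. The first leaf below $v$ precedes $x$, and by (3) its generation is at most that of $x$. So $p(x)$ lies below $v$. It does not lie below the edge from $v$ towards $x$, because $x$ is the first leaf below that edge.

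For a positive integer $b$, define a marked tree $U(S_i,b)$ as follows. For each $x\in S_i$, take a path with $\lceil\delta(x)/b\rceil$ edges. Proceeding from left to right, for each $x\ne x_1$:

- identify the initial vertex and first $\lfloor\alpha(x)/b\rfloor$ edges of its path with those of the path of $p(x)$;
- join the next edges of these two paths by a chord, called the chord of $x$.

These next edges exist because $\alpha(x)<\delta(x)$ and $\alpha(x)<\delta(p(x))$. Each chord joins a newly added edge to an earlier one, so the marked tree is acyclic.

Put $U_i=U(S_i,b_i)$. Then $U_0$ is a single edge, and the underlying tree of $U_L$ is $T$.

**Lemma 9.**

1. *$|U_i|\le5\cdot1024^i$.*
2. *If $n\ge2$ is a power of two dividing $b$, then $U(S_i,b/n)$ is an $n$-refinement of $U(S_i,b)$.*
3. *For $i<L$, the marked tree $U_{i+1}$ is obtained from $U(S_i,b_{i+1})$ by attaching bushes of height at most $2$.*

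**Proof.** *Part 1.* We have $w/b_i\le32^{i-1}$. By (2), $|S_i|\le1+1024^i\le2\cdot1024^i$. Therefore
$$|U_i|\le\sum_{x\in S_i}\Bigl(\frac{\ell(x)}{b_i}+2\Bigr)\le\frac{2w\sqrt{|S_i|}}{b_i}+2|S_i|\le5\cdot1024^i.$$

*Part 2.* Give the chord of $x$ the merging number
$$\lfloor n\alpha(x)/b\rfloor-n\lfloor\alpha(x)/b\rfloor\in\{0,\dots,n-1\}.$$
By Lemma 5, the cable has the identifications and chords required in $U(S_i,b/n)$. It remains to shorten the path of $x$ from $n\lceil\delta(x)/b\rceil$ edges to $\lceil n\delta(x)/b\rceil$ edges. This removes at most $n-1$ copies of its last edge.

That last edge lies on no other path. A chord meeting it is the chord of some $y$ with $y=x$ or $p(y)=x$. In either case $\alpha(y)<\delta(x)$, so
$$\lfloor n\alpha(y)/b\rfloor+1\le\lceil n\delta(x)/b\rceil.$$
Thus no band or chord meets the removed copies.

*Part 3.* Put $b=b_{i+1}$. Call the leaves in $S_i$ *old* and those in $S_{i+1}\setminus S_i$ *new*. A new leaf has $\ell\le b$.

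In the ordered set $S_{i+1}$, consider a maximal run $z_1,\dots,z_t$ of new leaves. It follows an old leaf $z_0$, and $p(z_k)=z_{k-1}$. Put $q_k=\lfloor\alpha(z_k)/b\rfloor$. Divide the run into segments, starting a segment at $k=1$ and whenever $q_k$ is smaller than all of $q_1,\dots,q_{k-1}$.

Consider a segment $z_k,\dots,z_l$, and put $q=q_k$. Since $q_1,\dots,q_{k-1}>q$, the paths of $z_{k-1}$ and $z_0$ share their first $q+1$ edges. Let $X$ be the last of these edges and $v$ its upper endpoint. The edge $X$ belongs to $U(S_i,b)$.

Since $q_k,\dots,q_l\ge q$, the parts of the paths of $z_k,\dots,z_l$ beyond depth $q$ form an ordered tree rooted at $v$. The chord of $z_k$ joins its first edge to $X$. The other chords join its consecutive sibling edges. So this tree is a bush at $(X,v)$.

To bound its height, fix $r$ with $k\le r\le l$. Let $a$ be the minimum of $\alpha(z_k),\dots,\alpha(z_r)$, and let $z_s$ be the last of these leaves attaining it. Then $a<(q+1)b$. In $T$, the leaves $z_s,\dots,z_r$ all descend from the same edge between depths $a$ and $a+1$, and $z_s$ is the first leaf below that edge. By (3),
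$$\delta(z_r)\le\delta(z_s)=a+\ell(z_s)<(q+2)b.$$
Thus the path of $z_r$ has at most $q+2$ edges, and the bush has height at most $2$. $\blacksquare$

## 6. Proof of Theorem 1(b)

Put
$$R_i=1024^i,\qquad e_i=2^{13}\cdot32^i,$$
so that $e_i^2/2=2^{25}R_i$.

**Proposition 10.** *For $0\le i\le L$, every marked tree obtained by attaching at most $5R_{i+1}$ ears at flags of $U_i$ is algebraic of degree $e_i$.*

**Proof.** We use induction on $i$.

**Base case.** The tree $U_0$ is a single edge $X$, and at most $5120$ ears are prescribed. Attach a one-edge bush $Y$ at the upper flag of $X$, and prescribe the same ears on $Y$. Let $Y^+$ be the full bush of Lemma 8. It has height at most $3$ and $t\le5121$ leaves. It suffices to realize $X$ with $Y^+$ attached, since we can then produce the ears on $Y$ and fold $Y$ with $X$.

Start with the curve $x^{512}+y^{512}=1$, which has one oval. Take a $2$-cable with $t+1$ rungs and apply $(*)$. By Lemma 4, this realizes in degree $1024$ the edge $X$ with a chain of length $t$ at its upper flag.

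A single edge is an $8$-refinement of itself. Apply Lemma 6 to obtain $X$ with $Y^+$ attached; in its proof $j=0$, so the required chain is at the upper flag. The cable satisfies
$$\kappa+2\rho\le15(t+1)<1024^2/2.$$
Lemma 4 gives the required degree $8\cdot1024=e_0$.

**Inductive step.** Let the target be $U_{i+1}$ with at most $5R_{i+2}$ prescribed ears. Put
$$U'=U(S_i,b_i/4),\qquad U''=U(S_i,b_{i+1}).$$
By Lemma 9, $U'$ is a $4$-refinement of $U_i$, and $U''$ is an $8$-refinement of $U'$. We work backwards from the target in three stages.

*First, reduce to full bushes on $U''$.* Attach to $U''$ the bushes of Lemma 9(3). Also attach a one-edge bush $Y_X$ at the upper flag of every edge $X$ of $U''$, and transfer to $Y_X$ the ears prescribed on $X$. These bushes have $|U_{i+1}|$ edges in total. Their number $r$ therefore satisfies
$$r\le|U_{i+1}|\le5R_{i+1}. \tag{4}$$

Replace each bush $P$ by the full bush $P^+$ of Lemma 8, and call the resulting marked tree $W$. The target is obtained from $W$ by applying Lemma 8 and then folding every $Y_X$ with $X$. The full bushes have height at most $4$, and their total number of edges is at most
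$$10R_{i+1}+5R_{i+2}<6\cdot2^{20}R_i.$$

*Second, reduce to chains on $U'$.* By Lemma 6, $W$ is obtained from an $8$-cable of a marked tree $V'$. This tree consists of $U'$ and $r$ chains of total length $t<6\cdot2^{20}R_i$. Since $|U'|\le20R_i$, we have $|V'|<7\cdot2^{20}R_i$.

*Third, reduce to ears on $U_i$.* By Lemma 7, $V'$ is obtained from a $4$-cable of a marked tree $V$ consisting of $U_i$ and $r$ ears. We have $|V|\le5R_i+5R_{i+1}<2^{13}R_i$.

By (4) and the inductive hypothesis, $V$ is algebraic of degree $e_i$. Its $4$-cable satisfies
$$\kappa+2\rho\le7|V|+2t<2^{24}R_i<e_i^2/2.$$
So $V'$ is algebraic of degree $4e_i$ by Lemma 4. The $8$-cable of $V'$ satisfies
$$\kappa+2\rho\le15|V'|<2^{27}R_i<(4e_i)^2/2.$$
So $W$, and hence the target, is algebraic of degree $32e_i=e_{i+1}$. $\blacksquare$

Apply the proposition with $i=L$ and no ears, and delete all chords. We obtain a nonsingular curve with no real points at infinity whose ovals form exactly $T$. Its degree is
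$$e_L=2^{13}\cdot32^L\le2^{23}\,w<10^7\,w.$$

To reach any larger degree $d$, multiply its homogeneous equation by a power of $x^2+y^2+z^2$, and also by $z$ if $d$ is odd. The product has no real singular points and has the same ovals. A small generic real perturbation makes it nonsingular over $\mathbb C$ without changing its real isotopy type. This proves Theorem 1(b). $\blacksquare$

## 7. Two remarks

**Nests are less constrained than multiple points.** For an integer $D$, take disjoint nests of depths $m_j=\lfloor D/\sqrt j\rfloor$, where $1\le j\le D^2$. This arrangement has $w=D$. Theorem 1 therefore gives curves of arbitrarily large degree $d$ with disjoint nests satisfying
$$\sum_j m_j^2\ge c\,d^2\log d$$
for an absolute constant $c>0$.

A nest of depth $m$ that arises by perturbing a singular point requires multiplicity at least $2m$. The multiplicities of a reduced curve of degree $d$ satisfy $\sum\mu_j(\mu_j-1)\le d(d-1)$. So for large $d$ these curves cannot be obtained by perturbing a reduced curve with each nest coming from a separate singular point.

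**The constants.** Harnack's curves of even degree $q$ have $q^2/2-O(q)$ empty ovals. Taking $m$ parallel copies gives curves of degree $d=mq$ with $N_m\ge(\tfrac12-o(1))\,d^2/m^2$ as $q\to\infty$. The best constant $K$ in the inequality $N_m\le Kd^2/m^2$ thus lies between $1/2$ and $49$. Its value remains open. I have not tried to optimize the constant in Theorem 1(b).
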